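# Onsager relations and fluctuation theorem for a hard-sphere fluid with diffuse boundary operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ elastic hard spheres in a smooth uniformly convex vessel of $\mathbb R^3$. The wall reflects diffusely, with a temperature and a tangential velocity that may vary from point to point. The number of spheres is arbitrary and the packing fraction may be as large as $0.55$. We prove that the stationary fluxes of energy and momentum are differentiable at equilibrium, that the response is given by a Green–Kubo formula, and that it satisfies the Onsager–Casimir relations. Arbitrarily far from equilibrium, we prove that the mean entropy production is positive and compute the large deviations of the entropy flow below this mean. It follows that the Gallavotti–Cohen relation holds up to the mean value and fails beyond it. The proofs rest on a controllability theorem for hard-sphere dynamics.

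## 1. Introduction

A gas enclosed by walls of non-constant temperature is the standard example of a system kept out of equilibrium. When the molecules do not interact, Lods, Mokhtar-Kharroubi and Rudnicki [18] gave a general theory of invariant densities and time asymptotics. Related one-particle models are studied in [6, 13].

For interacting molecules one also wants the laws of irreversible thermodynamics: positive entropy production, the Green–Kubo formula, reciprocity and the fluctuation relation. Bonetto, Lebowitz and Rey-Bellet [2] discuss these problems for Hamiltonian systems driven only at their boundary. Results of this kind are known for chains of oscillators [9, 20], for one thermostatted particle in a Lorentz gas [5], for Anosov systems [10] and for dynamics with noise in the bulk [15]. For fluids with thermal walls, the works [11, 12] treat stationary states for special classes of soft potentials; see also [23]. We know of no proof of these laws for hard spheres. The aim of this paper is to give one, at liquid densities.

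The centres of $N\ge3$ identical balls of unit mass and diameter $\sigma$ move in $\overline\Omega\subset\mathbb R^3$ and collide elastically. Let $n(x)$ be the *inward* unit normal. A *wall field* is a pair $F=(\beta,\gamma)$ of bounded Borel functions on $\partial\Omega$, with $\beta$ real and $\gamma$ tangent to $\partial\Omega$. We write $\|F\|$ for its supremum norm and set
$$F(x,v)=\tfrac12\beta(x)|v|^2-\gamma(x)\cdot v,\qquad F^*(x,v)=F(x,-v).$$
Fix $F$ with $\inf\beta>0$. A ball reaching the wall at $x$ leaves with a random velocity of density
$$M_F(x,v)=Z_F(x)^{-1}e^{-F(x,v)}\,(v\cdot n(x))_+ .\tag{1.1}$$
Thus the wall has temperature $1/\beta$ and velocity $\gamma/\beta$.

The law of the gas solves a collisionless transport equation in dimension $3N$. Its boundary operator is specular on the collision faces, and on the other faces it is diffuse in only three of the $3N$ velocity variables. The compactness method of [18] therefore does not apply.

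Let $t_0<t_1<\cdots$ be the times of the wall hits, $b_k$ their places, and $u_k,w_k$ the incoming and outgoing velocities. For a wall field $G$, put
$$J_t(G)=\sum_{t_k\le t}\big(G(b_k,u_k)-G(b_k,w_k)\big),\qquad S_t=J_t(F).$$
The functionals $J_t(G)$ record the energy and tangential momentum received by each part of the wall. The entropy received by the wall is $S_t$. Under the geometric Assumption 2.1, $J_t(G)/t$ converges almost surely to a constant $j_F(G)$. Our main results are the following.

1. *Second law* (Theorem 5.3). The entropy production $\bar s=j_F(F)$ is strictly positive, unless the wall is isothermal and moves rigidly.

2. *Linear response* (Theorem 5.4). At an equilibrium $F_0=(\beta_0,0)$,
$$j_{F_0+H}(G)=L(G,H)+O(\|G\|\,\|H\|^2),\qquad L(G,H)=L(H^*,G^*).$$
The form $L$ is a convergent sum of equilibrium correlations, and $2L(G,G)$ is the limiting variance of $J_t(G)/\sqrt t$. This variance vanishes only for conserved quantities.

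3. *Fluctuations* (Theorem 6.1). On the logarithmic scale,
$$\mathbb P(S_t\approx st)\asymp e^{t\min(s,0)}\qquad(s\le\bar s),$$
whereas values $s>\bar s$ are exponentially unlikely. So the relation $\mathbb P(S_t\approx st)/\mathbb P(S_t\approx-st)\asymp e^{st}$ holds if and only if $|s|\le\bar s$.

Two features of the last result have precedents. A flat piece of the rate function caused by slow particles was found in [16] for tracer models. A breakdown of the fluctuation relation caused by unbounded energy was found in [22] for a Langevin particle. Our use of time reversal follows [15, 20].

The main difficulty is to prove a spectral gap for the chain of wall hits. In a dense gas most balls are far from the wall, and the estimates must remain uniform near multiple collisions. We regard the outgoing velocities as controls, in the spirit of [8], and use two observations. A ball can be kept at a convex wall by short hops. Making it hop very fast amounts to bringing all other balls to rest. This forces certain reachable manifolds to be linear in the velocities, and the curvature of the spheres then spreads control from ball to ball.

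The number $N$ is fixed throughout. We obtain no information on the dependence of $L$ on $N$, and hence none on Fourier's law.

Section 2 fixes the setting. Section 3 states the controllability theorem and deals with multiple collisions. Section 4 proves the spectral gap. Sections 5 and 6 contain the main results. The geometric proof of controllability is postponed to Appendix A, and Appendix B recalls the facts we use about Markov chains.

## 2. Mathematical setting and useful formulae

### 2.1. Configurations

The set $\Omega$ is open, bounded and convex, with $\mathcal C^\infty$ boundary and principal curvatures in $(0,\kappa]$. We write $q=(x_1,\dots,x_N)$ and $p=(v_1,\dots,v_N)$. States differing by a permutation are identified, and labels are used when convenient.

A configuration $q\in\overline\Omega^N$ is *admissible* if $|x_i-x_j|\ge\sigma$ for $i\neq j$. Each contact has a normal $\nu\in\mathbb R^{3N}$.

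- For a *pair contact* $|x_i-x_j|=\sigma$, the nonzero components are $\nu_i=-\nu_j=(x_i-x_j)/\sigma$.
- For a *wall contact* $x_i\in\partial\Omega$, the only nonzero component is $\nu_i=n(x_i)$.

A collision is the reflection $p\mapsto p+\lambda\nu$, with impulse $\lambda=-p\cdot\nu>0$.

**Assumption 2.1.** The gas lives in a connected component $\mathcal Q$ of the set of admissible configurations, and:

**A1)** $\sigma\kappa\le1/20$;

**A2)** $\mathcal Q$ contains a configuration whose mutual distances are at least $1.1\,\sigma$;

**A3)** for each $q\in\mathcal Q$ there is $X\in\mathbb R^{3N}$ such that $X\cdot\nu\ge1$ for all contact normals of $q$.

The face-centred cubic lattice shows that some component satisfies A2) when $N\pi\sigma^3/(6|\Omega|)\le0.55$ and $\sigma$ is small. Some restriction on the component is natural, since jammed structures can form components of their own.

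Condition A3) excludes the balanced stresses considered in [1]. It makes $\mathcal Q$ locally a Lipschitz epigraph. Hence the interior of $\mathcal Q$ is connected, and every point of $\mathcal Q$ is the end of a path in the interior.

**Lemma 2.2.** *For almost every $\sigma$, condition* A3) *holds for all $N$ and all components.*

*Proof.* If it fails at $q$, a nontrivial nonnegative combination of contact normals vanishes. The wall normals are independent, so some pair contact is involved. Let $\phi$ be a smooth defining function of $\Omega$. Summing over the contacts of $q$, consider
$$\sum\lambda_{ij}|x_i-x_j|^2+\sum\mu_i\phi(x_i)$$
as a function of $(q,\lambda,\mu)$ with $\sum\lambda_{ij}=1$. Then $\sigma^2$ is a critical value of this function. There are countably many such functions, and Sard's theorem concludes. ∎

By strict convexity there is $c>0$ such that
$$(x'-x)\cdot n(x)\ge c\sigma\qquad(x\in\partial\Omega,\ x'\in\overline\Omega,\ |x-x'|=\sigma).\tag{2.1}$$
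So every collision pushes a ball lying on or near the wall towards the wall.

### 2.2. The boundary chain

A *boundary state* $y$ consists of a configuration in $\mathcal Q$ with one marked ball on the wall, together with the velocities of the other balls. Let $E(y)$ be the sum of their squared speeds, and let $dy$ be the natural Lebesgue measure. We call $y$ *frozen* if $E(y)=0$.

A trajectory is *regular* if it has finitely many events, each of them a single transversal collision or wall hit. We use three classical facts.

**(F1)** For almost every $(y,w)$ with $w\cdot n>0$, the trajectory is regular up to the next wall hit $(y',u)$. The map $(y,w)\mapsto(y',u)$ is bijective modulo null sets and carries $|w\cdot n|\,dy\,dw$ to $|u\cdot n|\,dy'\,du$. With specular walls and fixed spherical obstacles, the flow is defined almost everywhere for all times and preserves Lebesgue measure. See [4, Ch. 4] and [7, Ch. 6].

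**(F2)** The number of collisions between two wall hits is at most a constant $C_N$, because this holds for $N$ balls in $\mathbb R^3$ [3].

**(F3)** The quantity $q\cdot p$ grows at rate $|p|^2$ in free flight and increases at collisions. Hence the time to the next wall hit is at most $C/|p|$.

By (F1), the successive boundary states $Y_k$ form a Markov chain on a set of full measure. This set is invariant under scaling of the velocities and does not depend on $F$. We denote the transition operator by $P=P_F$ and put $\tau_k=t_{k+1}-t_k$, so that $\tau_k\le C/|w_k|$. Conservation of energy gives
$$E(Y_{k+1})=E(Y_k)+|w_k|^2-|u_{k+1}|^2.\tag{2.2}$$
For $F_0=(\beta_0,0)$ with $\beta_0$ constant, the measure $e^{-\beta_0E/2}dy$ is invariant. By (F1) and (2.2), the corresponding stationary sequence is invariant under time reversal, which sends $(b_k,u_k,w_k)$ to $(b_{-k},-w_{-k},-u_{-k})$.

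## 3. Steering the gas from the wall

### 3.1. Positions and moves

In this section we choose the outgoing velocities ourselves. Using short chords, a ball can shadow any path on the wall at any pace. We idealize such a ball as *parked*.

Fix $r\in\{1,2\}$ and a possibly empty set of *stuck* balls, at rest at given places. A *position* $(a,z)$ consists of $r$ parked balls at $a\in(\partial\Omega)^r$ and the states $z$ of the remaining *loose* balls, whose centres lie in $\Omega$. We require that the configuration belongs to $\mathcal Q$ and that no parked or loose ball has a pair contact. A position is *frozen* if the loose balls are at rest. For $r=1$, a position is a boundary state.

A non-parked ball $k$ is *exposed in the direction* $\omega\in\mathbb S^2$ if some chord of $\Omega$ starts at a parked ball, is tangent to the sphere $|x-x_k|=\sigma$ at the point $x_k-\sigma\omega\in\Omega$, and stays at distance $>\sigma$ from all other centres.

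**Definition 3.1.** The *moves* between positions are the following.

- *Flight.* The loose balls evolve for a time $t>0$, either with no event or with one transversal collision between two of them.
- *Slide.* The parked balls move along the wall, in zero time and without contact.
- *Exchange.* During a flight without collision, one loose ball reaches the wall and is parked. Later in the same flight, possibly after slides, one of the $r+1$ parked balls is launched inwards and takes its label.
- *Kick.* A loose ball exposed in the direction $\omega$ receives the velocity increment $\lambda\omega$, with $\lambda>0$. The parked ball passes to the other end of the chord.
- *Scaling.* All velocities are multiplied by a positive number.

A *route* is a finite sequence of moves. A set of positions is *invariant* if no move leaves it.

A kick is produced by a fast grazing collision. If $e$ is the direction of the chord, send the parked ball to the point of tangency with velocity $\Lambda e+(v_k\cdot\omega+\lambda)\omega$, with $\Lambda$ large. Consequently, a route without scalings is realized exactly by a regular trajectory, provided that each kick and slide is surrounded by flights. Every other route without scalings is a limit of such routes.

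The *controls* $c$ of a route are the durations, the final states of the launched balls, the vectors $\lambda\omega$ and the scaling factors. A route persists under small changes of the position and of $c$, and short slides keep the final parked places fixed. The final state of the loose balls is then a smooth function $\Phi(z,c)$, which is a submersion in $(z,c)$.

**Theorem 3.2.** *Let $r=1$, and let $\mathcal Z$ be a nonempty closed invariant set of positions. Suppose that:*

*(a) no stuck ball is exposed at a position of $\mathcal Z$;*

*(b) if a position stays in $\mathcal Z$ under all small changes of the state of a loose ball $j$, then its first event is not a single transversal collision of $j$ with a stuck ball.*

*Then there are no stuck balls, and $\mathcal Z$ contains every frozen position. Moreover, from some frozen position there is a route with $D_c\Phi$ surjective.*

The proof is given in Appendix A.

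### 3.2. Multiple collisions

Limits of regular trajectories may contain several events at the same instant. A *motion* is a trajectory in $\mathcal Q$, possibly of zero duration, whose velocity changes only through at most $C_N$ successive collisions. Several of them may occur at the same time.

**Definition 3.3.** A *trap* is a pair $(\mathcal B,\widehat{\mathcal B})$ of closed sets, consisting of boundary states and of phase points respectively. We require that $\mathcal B$ is nonempty and invariant under scaling, and that:

**(T1)** if $y\in\mathcal B$ and $w\cdot n>0$, then $(y,w)\in\widehat{\mathcal B}$;

**(T2)** each point of $\widehat{\mathcal B}$ with $p\ne0$ starts a motion in $\widehat{\mathcal B}$ at the end of which some ball lies on the wall with $v\cdot n\le0$, and marking this ball gives a point of $\mathcal B$.

Thus we choose the emitted velocities, but not the order of simultaneous events. A ball resting on the wall may be marked at any moment.

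**Proposition 3.4.** *For every trap, $\mathcal B$ contains all frozen positions with one parked ball and no stuck ball.*

*Proof.* Choose a point of $\mathcal B$ minimizing, in lexicographic order,
$$\Psi=(\text{number of pair contacts},\ \text{number of balls on the wall}).$$
By scaling and closedness we may take it frozen. Let $X$ be given by A3), and write $u^\top$ for the tangential part of $u$. As for billiards in a corner [21], we shall compare $X\cdot p$ with $|p|$.

*First step: the marked ball can be chosen without pair contact.* Fix a small $\eta>0$. Apply (T1) and (T2) alternately as long as the motions have zero duration. When ball $i$ is marked with incoming velocity $u$ (take $u=0$ at the start), emit it with velocity $w^\top+sn$, chosen as follows.

- If $|u^\top|\ge1$, take $w^\top=u^\top$.
- Otherwise take $|w^\top|=2$, with $w^\top\cdot X_i=2|X_i^\top|$.
- Take $s\in[\eta,2\eta]$ such that the new velocity differs from those of all other balls.

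After $K$ emissions and collisions of total impulse $I$, we have $X\cdot p\ge I+K\eta$. Between two uses of the second rule for the same ball, this ball receives an impulse of at least $1$. Hence
$$|p|^2\le4K\eta^2+4(N+2I)\le4N+8X\cdot p .$$
So $|p|\le C$ and $K\le C/\eta$, and a motion of positive duration eventually occurs.

In this motion, the last emitted ball has nonnegative normal velocity. By (2.1) it has received an impulse $O(\eta)$ since its emission. Its normal speed is at most $2\eta$ and its tangential speed is at least $1/2$. The motion therefore lasts a time $O(\eta)$, and no new pair contact appears.

Suppose that this ball had a pair contact. Then two touching balls have different velocities: either the pair in the last collision after the emission or, if there is none, the emitted ball and its neighbour. These two balls separate, so $\Psi$ decreases, which is impossible. The last marked state is thus minimal, and its marked ball has no pair contact.

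Freeze this state, and declare stuck all unmarked balls having a contact. Let $\mathcal Z$ be the set of positions with these stuck balls that belong to $\mathcal B$. It is closed and nonempty.

*Second step: $\mathcal Z$ is invariant.* Consider a regular trajectory of the non-stuck balls that starts in $\mathcal Z$ and avoids the stuck balls. The motions given by (T2) must follow it, but they may be interrupted when a stuck ball is marked. In that case emit this ball with velocity $u^\top+\eta n$.

After $K$ such emissions, the velocity vector $p'$ of the stuck balls satisfies $X\cdot p'\ge K\eta/2$ and $|p'|^2\le K\eta^2$, as long as these balls have moved little. Hence $K\le C$ and $|p'|\le C\eta$. Letting $\eta\to0$, we see that the trajectory lies in $\widehat{\mathcal B}$ and that its boundary states lie in $\mathcal B$. Invariance follows by closedness.

*Third step: (a) and (b) of Theorem 3.2 hold.* Consider a point of $\widehat{\mathcal B}$ at which a non-stuck ball $j$ hits a stuck ball $k$, with no other contact involving non-stuck balls. Put $\omega=(x_k-x_j)/\sigma$. Let $\mathsf C$ be the cluster of stuck balls connected to $k$ by pair contacts, and set $h=\sum_{l\in\mathsf C}(x_l-x_k)$. Assume that $\omega$ is not parallel to the wall normal at any ball of $\mathsf C$, nor to $h$ if $h\neq0$.

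Emit each marked stuck ball with velocity $u^\top+sn$, where $s\in\{1,2\}$. If this ball is in $\mathsf C$, choose $s$ so that the momentum of $\mathsf C$ has a nonzero component orthogonal to $\omega$. Each emission increases $X\cdot p$ by at least $1$ and $|p|^2$ by at most $4$. So the events at this instant are bounded in number. They have finitely many possible outcomes, which depend only on $\omega$ and $v_j\cdot\omega$.

We claim that in each outcome, either two touching balls of $\mathsf C$ have different velocities, or a ball of $\mathsf C$ lying on the wall is moving. Suppose that all of $\mathsf C$ has the same velocity $v$. Then $v\ne0$: this follows from the choice of $s$ if a ball of $\mathsf C$ was marked, and otherwise from the fact that $\mathsf C$ has received positive impulses along $\omega$. This proves the claim if $\mathsf C$ meets the wall.

If it does not, then $\mathsf C$ has at least two balls and $v$ is parallel to $\omega$. The balance of angular momentum about $x_k$ gives $h\times v=0$, so $h=0$. But $h\cdot v=\sum_{\mathsf C}(x_l-x_k)\cdot v_l$ equals $\sigma$ times the total impulse exchanged inside $\mathsf C$. So only $k$ has been set in motion, a contradiction. The claim follows.

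If the component of $v_j$ orthogonal to $\omega$ avoids a finite set, $j$ and $k$ also separate. If moreover a non-stuck ball reaches the wall soon enough, the next boundary state has a smaller value of $\Psi$.

If (b) failed, the second step would produce exactly this situation. We could choose $\omega$ and $v_j$ generically, and let the parked ball finish a hop just after the impact. If (a) failed, we could freeze the position, choose $\omega$ generically, and take for $j$ the parked ball sent with velocity $\Lambda e+\omega$, with $\Lambda$ large. Both cases contradict minimality, so Theorem 3.2 applies. ∎

## 4. Spectral gap of the boundary chain

### 4.1. Minorization

**Lemma 4.1.** *There are a frozen position $y^*$ with one parked ball and no stuck ball, a neighbourhood $O$ of $y^*$, nonempty open sets $O',O''$, and $k\in\mathbb N$, $\varepsilon>0$, such that*
$$P^{k}(y,\cdot),\ P^{k+1}(y,\cdot)\ge\varepsilon\mathbf 1_{O'}dy\quad(y\in O),\qquad P^k(y,\cdot)\ge\varepsilon\mathbf 1_{O}dy\quad(y\in O'').$$
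*These bounds use only trajectories with bounded velocities and duration.*

*Proof.* Apply Theorem 3.2 to the set of all positions without stuck balls. In the resulting route, the scalings can be moved to the beginning, where they have no effect. Inserting short flights preserves surjectivity, and a final slide varies $a$.

Thus regular trajectories from $y^*$ reach an open set of boundary states. They form countably many smooth families. By Sard's theorem, along one of them the final state is a submersive function of the emitted velocities. We may precede this trajectory by a closed loop of two or three hops. Since $M_F$ is locally bounded below on $\{v\cdot n>0\}$, the first bound follows.

Submersivity means that the map sending a trajectory to its pair of endpoints is a submersion. This property is preserved by time reversal, which fixes $y^*$. The second bound follows. ∎

**Lemma 4.2.** *Every set $\{E\le R\}$ is petite.*

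*Proof.* Let $\widetilde O$ be the open set of boundary states whose marked configuration is close to that of $y^*$, with arbitrary velocities. Scaling the trajectories of Lemma 4.1 shows that $\widetilde O\cap\{E\le R'\}$ is small for every $R'$. Also $\mathbb E_yE(Y_k)\le E(y)+Ck$. It therefore suffices to show that, from $\{E\le R\}$, the chain visits $\widetilde O$ within a bounded number of steps with probability bounded below.

Call a sequence $(y_\ell)$ *blocked* if $\mathbb P_{y_\ell}(Y_k\in\widetilde O)\to0$ for every $k\geq0$. If the assertion fails, there is a bounded blocked sequence. Let $\mathcal B$ be the set of limits of blocked sequences. Let $\widehat{\mathcal B}$ be the set of limits of phase points on regular trajectories whose next boundary states form a blocked sequence. Both sets are closed, by a diagonal argument.

The set $\mathcal B$ is invariant under scaling. Indeed, $\widetilde O$ is invariant, the emitted velocities are tight, and their densities before and after scaling are comparable on bounded sets.

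If $y_\ell\to y$ is blocked and $w\cdot n>0$, the Markov property gives $w_\ell\to w$ such that the next states are blocked. This is (T1). Property (T2) follows from (F2) and (F3) by compactness.

So we have a trap with $\mathcal B\cap\widetilde O=\varnothing$, contrary to Proposition 3.4. ∎

### 4.2. Dissipation at high energy

We must exclude that slow balls hit the wall indefinitely while the energy is stored elsewhere.

**Lemma 4.3.** *There is no sequence of regular trajectories, with initial speeds $|p|=R_\ell\to\infty$, such that for each fixed $k\ge1$ the velocities $u_k$ are bounded in $\ell$ and, for large $\ell$,*
$$|w_k-u_k-(1-2u_k\cdot n)n|\le2^{-k-1}.\tag{4.1}$$

*Proof.* Suppose there is one. The identity behind (F3) gives $\limsup_\ell R_\ell t_k\le C$, with $C$ independent of $k$. By (F2) we may extract a subsequence along which, for each $k$, $R_\ell t_k$ and the configuration at time $t_k$ converge, and the list of contacts used before $t_k$ is eventually constant. As $k\to\infty$, the limit configurations converge to some $q^*$.

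Let $\mathcal I$ be the set of contacts used infinitely often. They are contacts of $q^*$, and at least one is a wall contact. Divide the late events into consecutive blocks $0,1,\dots,K$, each using all contacts of $\mathcal I$ and no other. Start late enough and take $\ell$ large. Then $R_\ell$ times the total duration is as small as we wish, and a fixed $X$ satisfies $X\cdot\nu\ge1$ for $\nu\in\mathcal I$ throughout. Here the pair normals are extended off contact by the same formula.

By (2.1), a ball with a wall contact in $\mathcal I$ is only pushed outwards. Since it returns to the wall with bounded speed, its speed stays bounded, and it moves by $o(1)$. We may therefore replace its normal by a constant one. The wall events then read
$$p\mapsto p+\lambda\nu+\zeta,\qquad\lambda=1-2p\cdot\nu\ge\tfrac12,\qquad\sum|\zeta|\le1 .$$

Let $I$ be the total impulse on a subinterval $[s_1,s_2]$. We claim that
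$$I\le C\Big(1+\max_{\mathcal I}(\nu\cdot p)_-(s_1)\Big),\qquad I\le C\Big(1+\max_{\mathcal I}(\nu\cdot p)_+(s_2)\Big),\tag{4.2}$$
with $C$ independent of $K$.

Let $D$ be the first maximum. Put $p^*=p(s_1)+DX$ and $A=\sup|p-p^*|\le CR_\ell$. At time $s_1$ we have $\nu\cdot p^*\ge0$ on $\mathcal I$. For a pair with relative velocities $g$ in $p$ and $g^*$ in $p^*$,
$$\frac d{dt}\,\nu\cdot p^*=\frac{g\cdot g^*}{\sigma}\ge-\frac{|g-g^*|^2}{4\sigma}\ge-CA^2 .$$
A collision changes $|p-p^*|^2$ by $-2\lambda\nu\cdot p^*$. A wall event increases it by at most $\lambda+2A|\zeta|+|\zeta|^2$. Therefore
$$A^2\le|X|^2D^2+CIA^2(s_2-s_1)+I+2A+1 .$$
The growth of $X\cdot p$ gives $I\le|X|(2A+1)$. Since $(A+1)(s_2-s_1)$ is small, the first inequality in (4.2) follows. The same proof in reversed time gives the second.

Let $I_k\ge1/2$ be the impulse in block $k$. Each $\nu\cdot p$ is nondecreasing in flight, and its jumps in block $k$ have total size at most $CI_k$. In every block it is at most $1$ at some time and nonnegative at some time. Hence it is at most $CI_k$ at the start of block $k$, and at least $-CI_k$ at its end. By (4.2),
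$$I_1+\dots+I_K\le CI_0,\qquad I_0\le CI_k\quad(1\le k\le K).$$
This is impossible for large $K$. ∎

**Theorem 4.4.** *The chain is positive Harris recurrent, and its invariant probability $\pi_F$ is equivalent to $dy$. For all small $\theta>0$, with $V=e^{\theta E}$, we have*
$$\|P^k-\pi_F\|\le Ce^{-ck}$$
*as operators on the space $L^\infty_V$ of functions with $\sup|g|/V<\infty$.*

*Proof.* Let $c_0$ bound the second moment of $M_F$. We claim that there is $K$ such that, whenever $E(y)>K$, some $k=k(y)\le K$ satisfies
$$\mathbb E_y\min\big(|u_1|^2+\dots+|u_k|^2,\,K\big)\ge c_0k+1.\tag{4.3}$$
Otherwise there are states $y_\ell$ with $E(y_\ell)\to\infty$ along which each $u_k$ is tight. Suppose that, with probability at least $\delta>0$ for large $\ell$, the first $k-1$ hits have bounded incoming velocities and obey (4.1). Choose a bound on $u_k$ that fails with probability less than $\delta/2$. Given this bound, (4.1) holds at the $k$-th hit with probability bounded below. Induction and a diagonal choice of trajectories then contradict Lemma 4.3.

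By (2.2), (4.3) and the Gaussian tails of $M_F$, for small $\theta$ we have $P^{k(y)}V(y)\le\rho V(y)$ when $E(y)>K$, with $\rho=1-\theta/2$. Put $k(y)=1$ elsewhere, and define $T_0=0$ and $T_{i+1}=T_i+k(Y_{T_i})$. Then $\mathbb E_yV(Y_{T_i})\le\rho^iV(y)+C$. Summing over the last index $i$ with $T_i\le l$ gives
$$P^lV\le Cl\,(\rho^{l/K}V+1).$$
So $P^lV\le V/2+C$ for some $l$.

The chain thus returns to a sublevel set of $E$. By Lemmas 4.1 and 4.2 it is irreducible and aperiodic, and Theorem B.1 applies. Finally, the kernels $P_F$ all have the same null sets. So $\pi_F$ is equivalent to $\pi_{F_0}$, and hence to $dy$. ∎

## 5. Entropy production and linear response

From now on the initial law of the gas is absolutely continuous. Let $\mathbb E_F$ denote expectation for the stationary chain, and put
$$\Gamma_k(G)=G(b_{k+1},u_{k+1})-G(b_k,w_k).$$
This is an integrable function of $(Y_k,w_k)$, and $0<\mathbb E_F\tau_0<\infty$. For $t_k\le t<t_{k+1}$,
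$$J_t(G)=G(b_0,u_0)+\sum_{i<k}\Gamma_i(G)-G(b_k,w_k).\tag{5.1}$$
By the law of large numbers, $t_k\to\infty$ and
$$\frac{J_t(G)}t\longrightarrow j_F(G):=\frac{\mathbb E_F\Gamma_0(G)}{\mathbb E_F\tau_0}\qquad\text{almost surely.}$$

**Definition 5.1.** A wall field $G=(\beta,\gamma)$ is *conserved* if, almost everywhere, $\beta$ is constant and $\gamma(x)=\gamma_0+\varpi\times x$ for some vectors $\gamma_0,\varpi$.

Since $\gamma$ is tangential, it then vanishes unless $\Omega$ has an axis of revolution.

**Lemma 5.2.** *There is a measurable $g$ with $\Gamma_0(G)=g(Y_1)-g(Y_0)$ almost everywhere if and only if $G$ is conserved.*

*Proof.* If $G$ is conserved, then $\sum_iG(x_i,v_i)$ is constant between wall hits. We take for $-g$ the sum over the unmarked balls.

For the converse, we first show that a ball can be parked anywhere on the wall. By A1), $\Omega$ contains a ball of radius $20\sigma$. Contract the configuration of A2) by the factor $0.92$ about its centre. The mutual distances remain larger than $\sigma$, and the distances to the wall become at least $1.6\,\sigma$. Now move an extreme ball outwards to the wall and slide it.

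Consider two successive short chords $x\to x'\to x''$ of this ball, of durations $s_1,s_2$, while the other balls fly freely. Then
$$g(Y_2)-g(Y_0)=\frac{A_1}{s_1^2}+\frac{B_1}{s_1}+\frac{A_2}{s_2^2}+\frac{B_2}{s_2},$$
where
$$A_1=\tfrac12\big(\beta(x')-\beta(x)\big)|x'-x|^2,\qquad B_1=-\big(\gamma(x')-\gamma(x)\big)\cdot(x'-x),$$
and $A_2,B_2$ are defined likewise. The left side depends on the durations only through $s_1+s_2$. By Fubini's theorem, $A_1=B_1=0$ for almost all nearby $x,x'$.

So $\beta$ is locally constant. Next choose four generic, affinely independent points $x^{(i)}$ in a small piece of the wall. Subtract from $\gamma$ the rigid field that agrees with it at these points. The remainder at $x$ is orthogonal to all $x-x^{(i)}$, so it vanishes. The connectedness of $\partial\Omega$ concludes. ∎

**Theorem 5.3.** *Let Assumption 2.1 hold, and let $F$ be a wall field with $\inf\beta>0$. Then $\bar s=j_F(F)\ge0$, with equality if and only if $F$ is conserved.*

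*Proof.* Let $\varrho$ be the density of $\pi_F$, and put $g=\log(\varrho/Z_F)$. Since $\gamma$ is tangential, $Z_F^{-1}e^{-F(b_1,u)}|u\cdot n|$ is a probability density on incoming velocities. By (F1), the conditional law of $u_1$ given $Y_1$ has density $h$ with respect to it, where
$$\log h=\Gamma_0(F)+g(Y_0)-g(Y_1).$$
Since $\mathbb E_Fh^{-1}\le1$, the negative part of $\log h$ is integrable. Moreover $\mathbb E_F\log h\ge0$, with equality only if $h=1$ almost surely.

In particular, $g(Y_0)-g(Y_1)$ has an integrable negative part. Its ergodic averages tend to zero in probability, so its mean is zero. Hence $\mathbb E_F\Gamma_0(F)=\mathbb E_F\log h$, and Lemma 5.2 concludes. ∎

For example, if the wall is at rest and has two temperatures, heat flows at a strictly positive rate from the hot part to the cold part.

Now let $F_0=(\beta_0,0)$ with $\beta_0>0$ constant. For a wall field $G$, set $\overline G(x)=\int G(x,v)M_{F_0}(x,v)\,dv$ and
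$$\xi_k^G=G(b_k,w_k)-\overline G(b_k),\qquad\eta_k^G=G(b_k,u_k)-\overline G(b_k).$$

**Theorem 5.4.** *Let Assumption 2.1 hold. The Green–Kubo series*
$$L(G,H)=\frac1{\mathbb E_{F_0}\tau_0}\Big(\mathbb E_{F_0}[\xi_0^H\xi_0^G]-\sum_{k\ge1}\mathbb E_{F_0}[\xi_0^H\eta_k^G]\Big)$$
*converges exponentially fast, and the following hold.*

1. *As $\|H\|\to0$, $\ j_{F_0+H}(G)=L(G,H)+O(\|G\|\,\|H\|^2)$.*
2. *$L(G,H)=L(H^*,G^*)$.*
3. *$L(G,G)\ge0$, with equality if and only if $G$ is conserved.*
4. *If $F=F_0$ and $G$ is not conserved, then $J_t(G)/\sqrt t$ converges in law to a centred Gaussian of variance $2L(G,G)$.*

*Proof.* Put $\Delta_k=\eta^G_{k+1}-\xi^G_k$. It differs from $\Gamma_k(G)$ by a bounded telescoping term. The variable $\xi_k$ is centred given the past, including $u_k$. By time reversal, $\eta_k$ is centred given the future. So $\mathbb E_{F_0}\Delta_0=0$. Since $|\mathbb E_y\eta_1^G|\le CV(y)$, Theorem 4.4 gives the convergence of the series.

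Let $F=F_0+H$. By (1.1), for small $H$,
$$M_F=(1-H+\overline H)M_{F_0}+O\big(\|H\|^2e^{-\beta_0|v|^2/4}\big).$$
For small $\theta$ it follows that, in the operator norm of $L^\infty_V$,
$$(P_F-P_{F_0})g(y)=-\mathbb E_y[\xi_0^Hg(Y_1)]+O(\|H\|^2).$$
The drift inequality for $P_{F_0}^l$ persists under this perturbation, so $\pi_F(V)$ stays bounded. We now use
$$\pi_F-\pi_{F_0}=\pi_F(P_F-P_{F_0})\sum_{k\ge0}(P_{F_0}^k-\pi_{F_0}).$$
This identity first gives $\pi_F-\pi_{F_0}=O(\|H\|)$, and then
$$\mathbb E_F\Delta_0=-\sum_{k\ge0}\mathbb E_{F_0}[\xi_0^H\Delta_k]+O(\|G\|\,\|H\|^2).$$
Since $\tau_0\le C/|w_0|$, we also have $\mathbb E_F\tau_0=\mathbb E_{F_0}\tau_0+O(\|H\|)$. As $\mathbb E_{F_0}[\xi_0^H\xi_k^G]=0$ for $k\ge1$, assertion 1 follows.

Time reversal gives $\mathbb E_{F_0}[\xi_0^H\eta_k^G]=\mathbb E_{F_0}[\xi_0^{G^*}\eta_k^{H^*}]$. The symmetry $w^\top\mapsto-w^\top$ gives $\mathbb E_{F_0}[\xi_0^H\xi_0^G]=\mathbb E_{F_0}[\xi_0^{G^*}\xi_0^{H^*}]$. This proves assertion 2.

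The $\xi_k^G$ are mutually orthogonal, and so are the $\eta_k^G$. They have the same variance, and $\xi_k^G$ is orthogonal to $\eta_l^G$ for $l\le k$. Hence
$$\lim_{k\to\infty}\frac1k\,\mathbb E_{F_0}\Big(\sum_{i<k}\Delta_i\Big)^2=2L(G,G)\,\mathbb E_{F_0}\tau_0 .\tag{5.2}$$
The function $g(y)=\sum_{k\geq0}\mathbb E_y\Delta_k$ is square integrable, by Theorem 4.4 with $\theta/2$ in place of $\theta$. The variables $\Delta_k+g(Y_{k+1})-g(Y_k)$ are martingale differences whose variance is the limit in (5.2). So this limit vanishes only if $\Gamma_0(G)$ has the form in Lemma 5.2. Conversely, for conserved $G$ the sum in (5.2) is bounded in $L^2$. This proves assertion 3.

Assertion 4 follows from the functional central limit theorem of Appendix B, formula (5.1), and $t_k/k\to\mathbb E_{F_0}\tau_0$. ∎

**Remark 5.5.** By assertion 2, the thermal conductance and the friction are symmetric forms, while the cross coefficients are opposite:
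$$L\big((\beta,0),(0,\gamma)\big)=-L\big((0,\gamma),(\beta,0)\big).$$
This is the reciprocity between the heat transfer caused by moving the wall and the shear stress caused by heating it unevenly.

## 6. Fluctuations of the entropy flow

**Theorem 6.1.** *Let Assumption 2.1 hold, and let $F$ be any wall field with $\inf\beta>0$. Suppose that the initial density satisfies $f_0\le Ce^{-c|p|^2}$. Then, for every $s\le\bar s$,*
$$\lim_{\delta\to0}\liminf_{t\to\infty}\frac1t\log\mathbb P\Big(\Big|\frac{S_t}t-s\Big|<\delta\Big)=\lim_{\delta\to0}\limsup_{t\to\infty}\frac1t\log\mathbb P\Big(\Big|\frac{S_t}t-s\Big|<\delta\Big)=\min(s,0).$$
*For every $s>\bar s$, $\ \limsup_{t\to\infty}t^{-1}\log\mathbb P(S_t\ge st)<0$.*

We need the following consequence of the spectral gap.

**Lemma 6.2.** *Let $\varphi_k=\varphi(Y_k,w_k)$, with $|\varphi_0|\le C(1+|w_0|^2+|u_1|^2)$ and $\mathbb E_F\varphi_0<0$. For all small $\alpha>0$ there are $c,C>0$ such that*
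$$\mathbb E_y\exp\Big(\alpha\sum_{i<k}\varphi_i\Big)\le Ce^{-ck}V(y).$$

*Proof.* By (2.2), the operator $g\mapsto\mathbb E_y[e^{\alpha\varphi_0}g(Y_1)]$ on $L^\infty_V$ is analytic in $\alpha$ near $0$. By Theorem 4.4 and the perturbation theory of a simple isolated eigenvalue, its spectral radius is $1+\alpha\,\mathbb E_F\varphi_0+O(\alpha^2)$. ∎

*Proof of Theorem 6.1.* Take $\theta$ and $\alpha$ so small that the exponential moments of $f_0$ used below are finite.

*First step: $s>\bar s$.* Choose $s'\in(\bar s,s)$. For large $A$, Lemma 6.2 applies to $\varphi_k=\Gamma_k(F)-s'\min(\tau_k,A)$. Since $F$ is bounded below and $s'\ge0$, formula (5.1) gives
$$\mathbb E\,e^{\alpha(S_t-s't)}\le C+C\sum_{k\ge0}\mathbb E\exp\Big(\alpha F(b_0,u_0)+\alpha\sum_{i<k}\varphi_i\Big)\le C .$$
Markov's inequality concludes.

*Second step: upper bound for $s<0$.* Write $z_t=(q_t,p_t)$ for the state at time $t$. On paths with a given number of hits, (F1) and Liouville's theorem give
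$$dz_0\prod_k|w_k\cdot n|\,dw_k=dz_t\prod_k|u_k\cdot n|\,du_k .$$
Multiplication by $e^{-S_t}$ turns each emission density into $Z_F^{-1}e^{-F(b_k,u_k)}|u_k\cdot n|$. These are the transition densities of a process run backwards from $z_t$. Therefore, for every Borel set $B$,
$$\mathbb E\big[e^{-S_t}\mathbf 1_B(z_t)\big]\le\|f_0\|_\infty\,|B| .$$
In particular, $\mathbb P(S_t\le st,\ |p_t|\le t)\le Ct^{3N}e^{st}$.

By Lemma 6.2 with $\varphi_k=-\min(\tau_k,1)$, the probability of more than $t^2$ hits before time $t$ is $O(e^{-ct^2})$. The energy after each hit has a uniformly bounded exponential moment. Hence $\mathbb P(|p_t|>t)=O(e^{-ct^2})$, and the upper bound follows. For $0\le s\le\bar s$ the upper bound is trivial.

*Third step: lower bound.* Choose $\vartheta\in(0,1)$ with $|\vartheta\bar s-\max(s,0)|<\delta/2$, and put $l=\lfloor\vartheta t/\mathbb E_F\tau_0\rfloor$. We use the law of large numbers and the fact that $\pi_F(O'')>0$. With probability bounded below,
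$$t_l=\vartheta t+o(t),\qquad F(b_0,u_0)+\sum_{i<l}\Gamma_i(F)=\vartheta\bar st+o(t),\qquad Y_l\in O''.$$
By Lemma 4.1, with conditional probability at least $ct^{-3(N-1)}$, the chain then reaches a state near $y^*$ in which all speeds are at most $c/t$. This takes bounded time and changes the entropy flow by a bounded amount. The unmarked balls now move by at most $c$ before time $t$.

If $s\ge0$, emit the marked ball almost normally, with speed at most $c/t$. This has probability at least $ct^{-4}$, and no further hit occurs before time $t$.

If $s<0$, emit it along a short chord so that it lands during $[t-1/t,t)$. This has probability at least $t^{-C}$. Then emit it almost normally, with $F(b,w)\in[\,|s|t,|s|t+1]$. This has probability at least $t^{-C}e^{st}$. Its speed is $O(\sqrt t)$, so no further hit occurs before time $t$.

In both cases $|S_t/t-s|<\delta$ for large $t$. ∎

**Remark 6.3.** The theorem applies to the stationary state conditioned on any event on which its density and the energy are bounded. We do not know whether the stationary density itself has a Gaussian bound.

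## Appendix A. About the controlled flow

Here $z=(q,p)$ refers to the loose balls only. A non-parked ball is *touched* at a position if it is exposed, or if the first event is a single transversal collision between it and a loose ball. Up to short slides, this is an open condition.

### A.1. Reachable manifolds of minimal dimension

In this subsection $r\in\{1,2\}$, and scalings by negative numbers may be added to the moves. The use of reachable manifolds of maximal dimension goes back to Krener [14]. Identity (A.2) below is the geodesic invariance familiar from mechanical control theory [17].

**Proposition A.1.** *Every nonempty closed invariant set $\mathcal Z$ contains a nonempty closed invariant set $\mathcal A$ for which there is a set $\mathsf S$ of loose balls with the following properties.*

*(i) On $\mathcal A$, the other loose balls rest at fixed places and are never touched.*

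*(ii) From each position of $\mathcal A$, some route has $D_c\Phi$ onto the space of states $z_{\mathsf S}$.*

*Proof.* Define the *rank* of a position as the largest rank of $D_c\Phi$ over routes starting from it. It is lower semicontinuous and does not increase along moves. Let $d$ be its minimum on $\mathcal Z$.

A *leaf* is a $d$-dimensional manifold swept out, with fixed parked places, by varying the controls of a route of rank $d$ that starts from a position of $\mathcal Z$ of rank $d$. All statements about leaves are local.

No move lowers dimension. Indeed, an exchange forgets six coordinates and supplies six controls, and the other moves are local diffeomorphisms in $z$. The dimension cannot exceed $d$ either. Hence:

$$\text{a route applied to a leaf, with its controls varying, gives a leaf.}\tag{A.1}$$

In particular, the vector fields $(p,0)$ and $(0,p)$ are tangent to every leaf.

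*First step: leaves are linear in the velocities.* Let $z=(q,p)$ lie on a leaf $\mathcal L$, and put $K(z)=\{\delta p:(0,\delta p)\in T_z\mathcal L\}$. The frozen position $(q,0)$ belongs to $\mathcal Z$ and has rank $d$. Choose a route of rank $d$ from it, and set
$$\mathcal D_\varepsilon=(D_z\Phi)^{-1}(\operatorname{Range}D_c\Phi)\quad\text{at }(q,\varepsilon p).$$
For small $\varepsilon\ge0$, this space has dimension $d$ and depends continuously on $\varepsilon$. For $\varepsilon>0$ it contains the tangent space of the scaled leaf, by (A.1), and hence equals it.

Let $\operatorname{pr}(q,p)=q$. Letting $\varepsilon\to0$ gives
$$\mathcal D_0=\operatorname{pr}(T_z\mathcal L)\times K(z).$$
So $K(z)=K(q)$ depends only on $q$. Since $p\in K(q)$, the fibre of $\mathcal L$ over $q$ is open in $K(q)$ wherever $\operatorname{pr}$ has constant rank.

On such a piece, the orthogonal projection $\Pi(q)$ onto $K(q)^\perp$ is a smooth function on $\operatorname{pr}\mathcal L$. Each $p$ in the fibre is tangent to $\operatorname{pr}\mathcal L$, and differentiating $\Pi(q)p=0$ along the flight gives $(\partial_p\Pi)p=0$. This identity is polynomial in $p$. Therefore
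$$K\subset\operatorname{pr}(T\mathcal L),\qquad(\partial_e\Pi)\,e=0\quad\text{for all }e\in K.\tag{A.2}$$

*Second step: choice of $\mathsf S$.* Call a ball *split* on a leaf if its six coordinate directions are tangent everywhere. Let $m$ be the largest rank of $\operatorname{pr}$ on leaves. Among leaves on which this rank is constantly $m$, choose $\mathcal L$ with the most split balls, and let $\mathsf S$ be their set. Locally $\mathcal L=O\times\mathcal L'$, with $O$ open in the variables $z_{\mathsf S}$.

Fix $(q,p)\in\mathcal L$. We claim that no route from $(q,0)$ leads to a position where a loose ball $k\notin\mathsf S$ is touched.

Otherwise, take a shortest such route. Along it only balls of $\mathsf S$ move. Apply it to $\mathcal L$ scaled by a small $\varepsilon$. The result is a leaf $O_1\times\mathcal L_1'$, where $O_1$ is open and $\mathcal L_1'$ comes from $\mathcal L'$ by a free flight of duration $O(\varepsilon)$ and a scaling. So $\operatorname{pr}$ still has rank $m$ there.

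It suffices to show that, after a further kick or collision-free flight, all directions $\partial_{v_k}$ are tangent to this leaf. Their brackets with $(p,0)$ then show that $k$ is split, contrary to the choice of $\mathcal L$. If $k$ is exposed, this follows from (A.1), since the kicks $\lambda\omega$ fill an open set. It remains to treat a collision of $k$ with some $j\in\mathsf S$.

*Third step: the collision.* Let $\mathcal L^-$ and $\mathcal L^+$ be the leaves just before and just after the collision. Both extend smoothly to the contact hypersurface. Their boundaries correspond under $(q,p)\mapsto(q,\mathsf Rp)$, where $\mathsf R$ exchanges the components of $v_j$ and $v_k$ along $\omega=(x_k-x_j)/\sigma$.

The collision is transversal. So on the boundary $K^+=\mathsf RK^-$, and $\operatorname{pr}$ has rank $m$ on both sides. By the maximality of $m$, this rank is constant on $\mathcal L^+$ up to the boundary. By continuity, (A.2) holds for $K^+$ on the boundary.

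Move $x_j$ at unit speed along a great circle of the contact sphere, keeping all other coordinates fixed. Since $j$ is split, this is a curve in $\partial\mathcal L^-$, with $\dot q\in K^-$. Moreover $\mathsf R\dot q=\dot q$, so $\Pi^+\dot q=0$ along the corresponding curve in $\partial\mathcal L^+$. Differentiating and using (A.2), we get $\Pi^+\ddot q=0$.

Now $\ddot q$ is a nonzero multiple of $\omega$ placed in slot $j$. Applying $\mathsf R$, we find that $K^-$ contains $\omega$ placed in slot $k$. By the product structure, $K^-$ does not depend on $x_j$. As $\omega$ ranges over an open set, $K^-$ contains all directions $\partial_{v_k}$. This proves the claim.

Finally, let $\mathcal A$ be the closure of the set reachable from $(q,0)$. The claim gives (i), and hence $d\le6|\mathsf S|$. Also $d\ge6|\mathsf S|$, because the balls of $\mathsf S$ are split. Every position of $\mathcal A$ has rank at least $d$, which gives (ii). ∎

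### A.2. Two geometric lemmas

Call $\{|x-x_k|=\sigma\}$ the *sphere* of ball $k$. By A1), it is either transversal to the wall, or contained in $\overline\Omega$ and tangent to the wall at one point.

**Lemma A.2.** *(i) Suppose that a parked ball can slide arbitrarily close to a point $b\in\partial\Omega$ lying on the sphere of a non-parked ball, but not on that of another parked ball. Then, after a slide, some ball whose sphere contains $b$ is exposed by a chord arbitrarily close to $b$.*

*(ii) From every position, some non-parked ball can be exposed after slides.*

*Proof.* We first check that two spheres have only finitely many common points on the wall. Suppose that they meet along a circle tangent to the wall at some point. The circle has radius at most $\sqrt3\sigma/2$. Both centres lie on the inner side of the tangent plane, so the principal normal of the circle has component at least $1/2$ along $n$. Its normal curvature is then at least $1/(\sqrt3\sigma)>\kappa$, and the point is isolated.

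(i) Consider the boundary of the wall region accessible by sliding. If $b$ is isolated in this boundary, every sphere through $b$ is tangent to the wall, so there is only one. Otherwise, replace $b$ by a nearby boundary point lying on a single sphere. In both cases, the wall points near $b$ and outside this sphere form a connected accessible set.

Take $x\in\Omega$ on the sphere and close to $b$. The line through $x$ tangent to the sphere and orthogonal to $n(b)$ gives the required chord.

(ii) If the sphere of some non-parked ball meets the wall, slide the parked balls until a first contact with such a ball is about to occur, and apply (i). Otherwise, take a supporting plane of the union of these spheres that touches only one of them. Any line in this plane through the point of tangency gives a chord. Slide one parked ball to its end, and the other one, if any, away from it. ∎

For $l\ge3$, let $\mathcal W_l$ be the set of configurations of $l$ balls in $\overline\Omega$ with no pair contact and with at least two balls on the wall.

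**Lemma A.3.** *(i) Two points of $\mathcal W_l$ that are joined by a path without pair contacts are joined in $\mathcal W_l$.*

*(ii) Let a point of $\mathcal W_l$ be part of a configuration of $\mathcal Q$, and let $x\in\overline\Omega$. Then this point is joined in $\mathcal W_l$ to a configuration having a centre within distance $\sigma$ of $x$.*

*Proof.* (i) By strict convexity, the exit time of a ray from $\overline\Omega$ is continuous. Translate each configuration of the path as far as possible in a continuously varying direction. At the two endpoints, choose the direction to point outwards at a ball on the wall. Now some ball is always on the wall.

Next dilate about this ball until a second ball reaches the wall. This is the identity when two balls are already there, so it is well defined and continuous.

(ii) Follow a path through the interior of $\mathcal Q$ to the configuration of A2), and forget the other balls. If the centre $x_i$ nearest to $x$ is at distance $R>\sigma$, move it to $x+t(x_i-x)$, with $t$ decreasing from $1$ to $\sigma/R$. Put $\rho=(1-t)R$. The squared distance from this point to any other centre is at least
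$$1.21\,t\sigma^2+\rho^2\ge\frac{1.21\,\sigma^3}{\sigma+\rho}+\rho^2>\sigma^2 .$$
The last inequality holds because $(\sigma^2-\rho^2)(\sigma+\rho)\le\frac{32}{27}\sigma^3$.

Then move two other balls to the wall, one after the other. Each is chosen on the boundary of the convex hull of the centres and is moved along an outer normal, so distances increase. Finally apply (i). ∎

### A.3. Proof of Theorem 3.2

*First step.* Take $\mathcal A$ and $\mathsf S$ from Proposition A.1. By (ii) and sliding, $\mathcal A$ has interior points in the variables $(a,z_{\mathsf S})$. Moves send open sets to open sets, so we may replace $\mathcal A$ by the closure of its interior.

Let $\mathsf U$ be the set of non-parked balls outside $\mathsf S$, including the stuck ones. By (a), (b) and Proposition A.1(i), no ball of $\mathsf U$ is touched on $\mathcal A$. By Lemma A.2(ii), $\mathsf S\ne\varnothing$.

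*Second step: recurrence.* For fixed $a$, consider the specular billiard of the balls of $\mathsf S$, with all other balls as fixed obstacles. Almost every trajectory starting in the slice $\mathcal A_a$ stays in it, for the following reasons.

- A reflection on the wall is a limit of exchanges.
- A reflection on the parked ball is almost surely a limit of kicks, by the construction in Lemma A.2(i).
- The balls of $\mathsf U$ are never hit.

The flow preserves a finite Gaussian measure, so $\mathcal A_a$ is also backward invariant modulo null sets. Since $\mathcal A$ is the closure of its interior, it is invariant under all regular billiard trajectories that avoid the obstacles, in both time directions.

*Third step: two parked balls.* Let $\mathcal A_2$ be the set of positions with $r=2$ obtained from $\mathcal A$ when a single loose ball reaches the wall. By exchanges and the second step, it does not matter which of the two balls arrived, nor with which velocity. It follows that $\mathcal A_2$ is closed. It is nonempty: between wall hits, $\sum_{\mathsf S}(x_j-a)\cdot v_j$ grows at least linearly, so almost every trajectory reaches the wall.

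Apart from scalings, each move with $r=2$ is a limit of regular trajectories in which one parked ball is kept still, the others hop or travel along a chord, and the roles are swapped at wall hits. So $\mathcal A_2$ is invariant. By the second step, the same argument applies to the set $-\mathcal A_2$ with reversed velocities.

Thus $\mathcal A_2\cap(-\mathcal A_2)$ is closed and invariant, even under negative scalings. It is nonempty, since it contains the frozen positions of $\mathcal A_2$. Apply Proposition A.1 to it, with negative scalings allowed. We obtain a set $\mathcal A'$ and a set of balls $\mathsf S'$.

Let $\mathsf U'\supset\mathsf U$ be the set of the other non-parked balls. No ball of $\mathsf U'$ is touched on $\mathcal A'$. For a stuck ball, this is because it would then be touched on $\mathcal A$. By Lemma A.2(ii), $\mathsf S'\neq\varnothing$.

*Fourth step: steering.* With negative scalings, every move can be undone. Let $y\in\mathcal A'$ be frozen, and take a route from $y$ as in Proposition A.1(ii). Any position obtained from $y$ by a small change of $z_{\mathsf S'}$ can be sent to the same endpoint, so it belongs to $\mathcal A'$. By scaling, *the balls of $\mathsf S'$ may be given arbitrary velocities at any frozen position of $\mathcal A'$.*

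Put $l=|\mathsf S'|+2$. Consider a point of $\mathcal W_l$ whose centres are all at distance $>\sigma$ from those of $\mathsf U'$. Any two frozen positions near it can be joined by straight displacements, slides and exchanges. So if one of them belongs to $\mathcal A'$, they all do. Hence $\mathcal A'$ follows every path in $\mathcal W_l$ that starts at one of its positions, up to the first contact with $\mathsf U'$.

If $\mathsf U'\ne\varnothing$, Lemma A.3(ii) provides a path leading to such a contact. Take a frozen position of $\mathcal A'$ close to it. If the approaching ball is loose, send it towards $\mathsf U'$ in a generic direction. If it is parked, apply Lemma A.2(i). In both cases a ball of $\mathsf U'$ is touched, which is impossible.

So $\mathsf U'=\mathsf U=\varnothing$. There are no stuck balls, and Proposition A.1(ii) gives a route with $D_c\Phi$ surjective from any frozen position of $\mathcal A$.

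By Lemma A.3(i), $\mathcal A'$ contains every position with two parked balls. Finally, take a frozen position with one parked ball, at $a$. Dilate it about $a$ until a second ball reaches the wall; after a small perturbation, only one does. Starting from there with velocities $a-x_j$, we return to the given configuration within $\mathcal A$. Scaling and closedness show that the frozen position belongs to $\mathcal Z$. ∎

## Appendix B. Reminders on Markov chains

A set $C$ is *small* if $P^k(y,\cdot)\ge\mu$ for all $y\in C$, for some $k$ and some nonzero measure $\mu$. It is *petite* if this holds for a convex combination of the powers $P^k$. The following statement combines Theorems 10.4.9, 16.0.1, 17.1.7 and 17.4.4 of [19].

**Theorem B.1.** *Let $P$ be irreducible and aperiodic. Let $V\ge1$ be finite, with petite sublevel sets. Suppose that $PV\le CV$ and that $P^lV\le V/2+C$ for some $l$. Then the chain is positive Harris recurrent, its invariant probability $\pi$ is equivalent to the maximal irreducibility measure, and $\|P^k-\pi\|\le Ce^{-ck}$ on $L^\infty_V$.*

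*For a positive Harris chain with any initial law, the law of large numbers holds for $\pi$-integrable functions. The functional central limit theorem holds for a centred function whose Poisson equation has a solution in $L^2(\pi)$ and whose asymptotic variance is positive.*

In Sections 5 and 6, the limit theorems are applied to the chain $(Y_k,w_k)$.

## References

[1] Y. Baryshnikov, P. Bubenik, M. Kahle, Min-type Morse theory for configuration spaces of hard spheres, *Int. Math. Res. Not.* (2014).

[2] F. Bonetto, J. L. Lebowitz, L. Rey-Bellet, Fourier's law: a challenge to theorists, in *Mathematical Physics 2000*; arXiv:math-ph/0002052.

[3] D. Burago, S. Ferleger, A. Kononenko, Uniform estimates on the number of collisions in semi-dispersing billiards, *Ann. of Math.* **147** (1998).

[4] C. Cercignani, R. Illner, M. Pulvirenti, *The Mathematical Theory of Dilute Gases*, Springer, 1994.

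[5] N. Chernov, G. Eyink, J. L. Lebowitz, Ya. G. Sinai, Steady-state electrical conduction in the periodic Lorentz gas, *Comm. Math. Phys.* **154** (1993).

[6] T. Chumley, R. Feres, Entropy production in random billiards, arXiv:1904.08924.

[7] I. P. Cornfeld, S. V. Fomin, Ya. G. Sinai, *Ergodic Theory*, Springer, 1982.

[8] J.-P. Eckmann, P. Jacquet, Controllability for chains of dynamical scatterers, *Nonlinearity* **20** (2007).

[9] J.-P. Eckmann, C.-A. Pillet, L. Rey-Bellet, Entropy production in nonlinear, thermally driven Hamiltonian systems, *J. Stat. Phys.* **95** (1999).

[10] G. Gallavotti, E. G. D. Cohen, Dynamical ensembles in stationary states, *J. Stat. Phys.* **80** (1995).

[11] S. Goldstein, C. Kipnis, N. Ianiro, Stationary states for a mechanical system with stochastic boundary conditions, *J. Stat. Phys.* **41** (1985).

[12] S. Goldstein, J. L. Lebowitz, E. Presutti, Mechanical system with stochastic boundaries, in *Random Fields (Esztergom, 1979)*, Colloq. Math. Soc. János Bolyai **27**.

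[13] K. Khanin, T. Yarmola, Ergodic properties of random billiards driven by thermostats, arXiv:1301.4049.

[14] A. J. Krener, A generalization of Chow's theorem and the bang-bang theorem to nonlinear control problems, *SIAM J. Control* **12** (1974).

[15] J. L. Lebowitz, H. Spohn, A Gallavotti–Cohen-type symmetry in the large deviation functional for stochastic dynamics, *J. Stat. Phys.* **95** (1999).

[16] R. Lefevere, M. Mariani, L. Zambotti, Large deviations of the current in stochastic collisional dynamics, *J. Math. Phys.* **52** (2011).

[17] A. D. Lewis, R. M. Murray, Configuration controllability of simple mechanical control systems, *SIAM J. Control Optim.* **35** (1997).

[18] B. Lods, M. Mokhtar-Kharroubi, R. Rudnicki, Invariant density and time asymptotics for collisionless kinetic equations with partly diffuse boundary operators, arXiv:1812.05397.

[19] S. Meyn, R. L. Tweedie, *Markov Chains and Stochastic Stability*, 2nd ed., Cambridge University Press, 2009.

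[20] L. Rey-Bellet, L. E. Thomas, Fluctuations of the entropy production in anharmonic chains, *Ann. Henri Poincaré* **3** (2002).

[21] Ya. G. Sinai, Billiard trajectories in a polyhedral angle, *Russian Math. Surveys* **33** (1978).

[22] R. van Zon, E. G. D. Cohen, Extension of the fluctuation theorem, *Phys. Rev. Lett.* **91** (2003).

[23] T. Yarmola, Sub-exponential mixing of open systems with particle-disk interactions, arXiv:1302.6083.
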